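\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\let\le\leqslant
\let\ge\geqslant
\let\epsilon\varepsilon
\let\setminus\smallsetminus
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Ex}[equation]{Example}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CN}{\mathcal N}
\newcommand{\hh}{\hat h}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Existence and number of postcritically finite morphisms\\ in positive characteristic}
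\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every degree $d$ there is a bound $p_0$ such that exactly the same combinatorial types of postcritically finite morphisms $\BP^1\to\BP^1$ of degree $d$ occur in any characteristic $p>p_0$ as over~$\BC$. For types with at least five postcritical points, the number of morphisms in characteristic $p$ is asymptotic to the number over $\BC$ as $p\to\infty$, uniformly in the type. In degree $2$ all but finitely many types occur in every odd characteristic, apart from those with two cycles of length~$2$, which occur in none. The main tool is an $abc$ theorem for iterated morphisms over function fields of positive characteristic.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A morphism $f\colon\BP^1\to\BP^1$ is postcritically finite if its critical points have finite orbits. These orbits, with the action of $f$ and the ramification indices, form its \emph{mapping scheme}, also called its ramification portrait. Over $\bar\BF_p$ every separable morphism is postcritically finite, while over $\BC$ such morphisms are rare. This paper compares the two collections.

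Pink \cite{Pink} showed that in odd characteristic only finitely many quadratic morphisms have a given mapping scheme (see also Benedetto-Ingram-Jones-Levy \cite{BIJL} and Levy \cite{Levy}), and that all of them lift to characteristic zero. He exhibited a mapping scheme which occurs over $\BC$ but not in characteristic~$3$, and asked which mapping schemes occur in which characteristic. A single mapping scheme can be lost at only finitely many primes. The difficulty is to control all of them at once.

\medskip
We prove a converse to the lifting theorem in every degree~$d$. Let $\nu(\Gamma,p)$ be the number of conjugacy classes of morphisms marked by the mapping scheme $\Gamma$ in characteristic~$p$. Corollary \ref{Lefschetz} says that \emph{for $p>p_0(d)$ a mapping scheme of degree $d$ occurs in characteristic $p$ if and only if it occurs over~$\BC$}, and that for $p>p_0(d,\epsilon)$ we have
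$$(1-\epsilon)\,\nu(\Gamma,0)\ \le\ \nu(\Gamma,p)\ \le\ \nu(\Gamma,0)$$
for every $\Gamma$ with at least five postcritical elements. The factor $1-\epsilon$ is needed: for infinitely many $p$ a positive proportion of the complex morphisms is lost, even in the limit $|\Gamma|\to\infty$ (Example \ref{Loss}).

Behind this lies the fact that all obstructions have bounded size. A mapping scheme occurs as soon as its pieces with at most $N(d)$ elements occur, and then $\nu(\Gamma,p)$ has the order of magnitude $d^{|\Gamma|}$ (Corollary \ref{LocalGlobal}). We prove this in characteristic zero, in all but finitely many positive characteristics, and for $d=2$ in every odd characteristic. For $d=2$ we also determine the obstructions, which answers Pink's question up to a finite list: \emph{all but finitely many quadratic mapping schemes without two cycles of length $2$ occur in every characteristic $\ne2$} (Corollary \ref{Quadratic}).

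\medskip
Over $\BC$, Floyd-Kim-Koch-Parry-Saenz \cite{FKKPS} realized all polynomial portraits, so these now occur in every characteristic $p>p_0(d)$. Saenz-Samji \cite{SS} classified the bicritical portraits all of whose topological realizations are unobstructed. Morphisms with periodic critical points were counted by Kiwi-Rees \cite{KR} for $d=2$, and asymptotically, for disjoint cycles, by Gauthier-Okuyama-Vigny \cite{GOV}. Such results do not say whether anything survives modulo~$p$. For comparison, there are many roots of unity of order $p^n$ in $\BC$ and none in~$\bar\BF_p$.

All our results come from one asymptotic formula, Theorem \ref{Main}. Cutting the long chains out of $\Gamma$ leaves a core of bounded size, on whose moduli space we must solve equations $f^{n_i}(a_i)=b_i$. We impose these one at a time, as Ghioca-Nguyen-Tucker \cite{GhNT} did for a related problem in characteristic zero. To see that the equations have large degree we adapt Ingram's lower bound for the critical height \cite{Ingram} to function fields (Section \ref{Heights}). The main problem is that the solutions might all be concentrated, with high multiplicity, at degenerate points. Theorem \ref{ABC} excludes this by showing that almost all zeros of $f^n(a)-b$ are simple. In characteristic zero Gratton-Nguyen-Tucker \cite{GrNT} obtained results of this kind from Yamanoi's theorem \cite{Yamanoi}, whose proof is analytic. In characteristic $p$, integral points in orbits and primitive divisors were treated by Carney-Hindes-Tucker \cite{CHT}. We use auxiliary differential polynomials, an idea going back to Kolchin \cite{Kolchin} and Osgood \cite{Osgood}. The new input is that the first order jets of iterated preimages do not concentrate on any curve of small degree (Section \ref{Jets}).

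\medskip
Several questions remain. First, we have not computed any of the constants; what is the exceptional list for $d=2$? Second, how fast does the proportion of lost morphisms decay with~$p$? Third, what happens for $p\le d$, where postcritically finite morphisms move in large families (see Ingram \cite{IngramP})?

\bigskip\bigskip
\noindent{\bf\Large Part I: Counting marked morphisms}

\section{Mapping schemes}

We fix the degree $d\ge2$ throughout.

\begin{Def}
A \emph{partial mapping scheme} is a finite set $\Delta$ with weights $e\colon\Delta\to\BZ_{\ge1}$ and a map $\tau$ from a subset of $\Delta$ to~$\Delta$, such that
$$\sum_{\gamma\in\Delta}(e(\gamma)-1)=2d-2\qquad\text{and}\qquad\sum_{\tau(\gamma)=\gamma'}e(\gamma)\le d\quad\text{for all $\gamma'\in\Delta$.}$$
The elements where $\tau$ is undefined are the \emph{ends}. The elements of weight $>1$ are \emph{critical}, and their images under $\tau^u$ for $u\ge1$ are \emph{postcritical}. We call $\Delta$ \emph{large} if it has at least five postcritical elements. We call it a \emph{mapping scheme} if it has no ends and each element is critical or postcritical. A \emph{piece} of a mapping scheme is a subset containing the critical elements, with the induced weights and partial map.
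\end{Def}

For $d=2$ these are the mapping schemes of \cite{Pink} with the critical elements adjoined.

\begin{Def}
Let $\Delta$ be large with ends $a_1,\dots,a_r$, where $r\ge1$ and no end is critical. Let $b_1,\dots,b_r$ be distinct elements outside the image of~$\tau$. For $n=(n_1,\dots,n_r)\in\BZ_{\ge2}^r$ let $\Delta(n)$ be obtained by inserting a chain of $n_i-1$ new elements of weight $1$ from each $a_i$ to~$b_i$, so that $\tau^{n_i}(a_i)=b_i$. If the $\Delta(n)$ are mapping schemes, we call $\Delta$ with these data a \emph{core}. We put $|n|:=\sum n_i$, so that $|\Delta(n)|=|\Delta|+|n|-r$.
\end{Def}

\begin{Lem}\label{Subsequence}
Any sequence of mapping schemes whose cardinalities tend to infinity has a subsequence of the form $\Delta(n)$ with a fixed core $\Delta$ and $\min n_i\to\infty$.
\end{Lem}

\begin{proof}
Call an element special if it is critical or has several preimages. Elements without preimage are critical, and they are at least as numerous as those with several preimages. So there are at most $4d-4$ special elements. Every cycle contains one. Thus the mapping scheme consists of boundedly many chains leading from one special element to the next. After passing to a subsequence, the pattern of these chains is constant, and the length of each is constant or tends to infinity. From each chain $x_0\mapsto\dots\mapsto x_L$ of the second kind remove $x_6,\dots,x_{L-2}$, and put $a_i:=x_5$ and $b_i:=x_{L-1}$. Some critical orbit enters such a chain, and the first one that it enters supplies five postcritical elements of what remains.
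\end{proof}

\section{Marked morphisms}

Let $k$ be an algebraically closed field of characteristic $p$, where $p=0$ or $p>d$.

\begin{Def}
A \emph{$\Delta$-marked morphism} over $k$ is a morphism $f\colon\BP^1_k\to\BP^1_k$ of degree $d$ with an injection $s\colon\Delta\to\BP^1(k)$, such that $f$ has ramification index $e(\gamma)$ at~$s(\gamma)$, and $f(s(\gamma))=s(\tau(\gamma))$ whenever $\tau(\gamma)$ is defined. If one exists, we say that $\Delta$ \emph{occurs in characteristic~$p$}. For a mapping scheme $\Gamma$ we let $\nu(\Gamma,p)$ be the number of $\Gamma$-marked morphisms over $k$ up to conjugation.
\end{Def}

Let $P(f)$ be the set of points $f^u(c)$ with $c$ critical and $1\le u\le5$. If $f$ has at least five postcritical points, then $|P(f)|\ge5$, because once a value of $u$ contributes no new point, no later one does. We call $f$ \emph{normalized} if $|P(f)|\ge5$ and $0,1,\infty\in P(f)$. The following construction is standard; compare \cite{Pink} and Doyle-Silverman \cite{DS}.

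\begin{Prop}\label{Moduli}
Let $\Delta$ be large with $r\ge0$ ends. The conjugacy classes of $\Delta$-marked morphisms over $k$ are the $k$-points of a scheme $M_\Delta$ over $\BZ[1/d!]$ which is cut out by $m-r$ equations in an open subscheme of some~$\BA^m$. The morphisms parametrized by $M_\Delta$ are normalized.
\end{Prop}

\begin{proof}
Choose three distinct elements $\tau^u(\gamma)$ with $\gamma$ critical and $1\le u\le5$, and use up the conjugation by placing them at $0,1,\infty$. Choose $\gamma_0$, not an end, such that neither $\gamma_0$ nor $\tau(\gamma_0)$ is placed at~$\infty$, and write $f=A/B$ with $B(s(\gamma_0))=1$. The other marked points and the coefficients of $A,B$ are $m=|\Delta|+2d-1$ coordinates. The open conditions are that $s$ is injective and the resultant is non-zero. Besides the scaling there are $|\Delta|-r$ equations $f(s(\gamma))=s(\tau(\gamma))$, and $2d-2$ equations saying that the Wronskian of $f$ vanishes to order $\ge e(\gamma)-1$ at each~$s(\gamma)$. The Wronskian is a non-zero binary form of degree $2d-2$, so these orders are exact.
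\end{proof}

The normalized morphisms form a locally closed subscheme $\CN\subset\BP^{2d+1}$ over $\BZ[1/d!]$. Let $\sigma_t$ be the morphism from $\CN$ to an affine space given by the elementary symmetric functions of the fixed point multipliers of each of $f,f^2,\dots,f^t$.

\begin{Def}
A characteristic $p$, with $p=0$ or $p>d$, is \emph{admissible} if some $\sigma_t$ is quasi-finite in characteristic~$p$.
\end{Def}

\begin{Prop}\label{Admissible}
Zero and all but finitely many primes are admissible, and one value of $t$ works for all admissible~$p$. For $d=2$ every odd prime is admissible.
\end{Prop}

\begin{proof}
A conjugacy class has only finitely many normalized members. By McMullen \cite[Cor.~2.3]{McMullen}, the multipliers up to some period determine a complex morphism of degree $d$ up to finitely many conjugacy classes, apart from the flexible Latt\`es morphisms. These have only four postcritical points. So some $\sigma_t$ is quasi-finite over~$\BQ$, hence over a dense open subset of $\operatorname{Spec}\BZ$. Enlarge $t$ to accommodate the finitely many other admissible primes. For $d=2$ the fixed point multipliers determine the conjugacy class in every characteristic, by Silverman \cite{Silverman}.
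\end{proof}

\begin{Thm}\label{Main}
For every core $\Delta$ there are real numbers $\vol(\Delta,p)$, indexed by the admissible characteristics, with the following properties.
\begin{enumerate}
\item[(a)] As $\min n_i\to\infty$, the quotient $\nu(\Delta(n),p)/d^{|n|}$ tends to $\vol(\Delta,p)$, uniformly in~$p$.
\item[(b)] If $\Delta$ occurs in characteristic $p$, then $\vol(\Delta,p)$ lies between two positive constants depending only on~$\Delta$. Otherwise it is zero.
\item[(c)] As $p\to\infty$, we have $\vol(\Delta,p)\to\vol(\Delta,0)$.
\end{enumerate}
\end{Thm}

The proof occupies Part II. Along the way we will see that $\nu(\Gamma,p)$ is finite for large $\Gamma$ and admissible $p$ (Lemma \ref{Dimension} with $r=0$). By the argument of \cite[Cor.~3.5, 3.6]{Pink} this gives
\begin{equation}\label{Lift}
\nu(\Gamma,p)\le\nu(\Gamma,0).
\end{equation}
Indeed, every irreducible component of $M_\Gamma$ has dimension $\ge1$ by Proposition \ref{Moduli}, so none lies in the fiber over~$p$. Thus every $\bar\BF_p$-point is the reduction of a $\bar\BQ_p$-point.

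\begin{Cor}\label{Lefschetz}
For every $0<\epsilon<1$ there exists $p_0=p_0(d,\epsilon)$ such that for all primes $p>p_0$:
\begin{enumerate}
\item[(a)] Every large mapping scheme $\Gamma$ satisfies $(1-\epsilon)\,\nu(\Gamma,0)\le\nu(\Gamma,p)\le\nu(\Gamma,0)$.
\item[(b)] An arbitrary mapping scheme occurs in characteristic $p$ if and only if it occurs in characteristic zero.
\end{enumerate}
\end{Cor}

\begin{proof}
The upper bound is (\ref{Lift}). Suppose that the lower bound fails along a sequence of pairs $(\Gamma,p)$ with $p\to\infty$. For fixed $\Gamma$ we have $\nu(\Gamma,p)=\nu(\Gamma,0)$ for almost all~$p$, since $M_\Gamma$ is of finite type. Hence $|\Gamma|\to\infty$, and by Lemma \ref{Subsequence} we may assume that $\Gamma=\Delta(n)$ with $\min n_i\to\infty$. Failure requires $\nu(\Gamma,0)>0$, so $\Delta$ occurs in characteristic zero. By Theorem \ref{Main} both $\nu(\Gamma,p)/d^{|n|}$ and $\nu(\Gamma,0)/d^{|n|}$ tend to $\vol(\Delta,0)>0$, a contradiction.

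This proves (a), and (b) for large~$\Gamma$. The other mapping schemes are finite in number, and the occurrence of each is the non-emptiness of a fiber of a scheme of finite type over~$\BZ$.
\end{proof}

\begin{Cor}\label{LocalGlobal}
There are positive constants $N,c_1,c_2$, depending only on~$d$, such that for every admissible $p$ and every mapping scheme~$\Gamma$:
\begin{enumerate}
\item[(a)] $\Gamma$ occurs in characteristic $p$ if and only if all its pieces of cardinality $\le N$ do.
\item[(b)] If $\Gamma$ is large and occurs in characteristic $p$, then $c_1d^{|\Gamma|}\le\nu(\Gamma,p)\le c_2d^{|\Gamma|}$.
\end{enumerate}
\end{Cor}

\begin{proof}
Otherwise take counterexamples $(\Gamma,p)$ for $N\to\infty$, or $c_1\to0$, or $c_2\to\infty$. Then $|\Gamma|\to\infty$, in the last case by (\ref{Lift}). So we may assume that $\Gamma=\Delta(n)$ as in Lemma \ref{Subsequence}. The core $\Delta$ is a piece of $\Gamma$ of fixed size, so from some point on it occurs in characteristic~$p$. By Theorem \ref{Main} the quotient $\nu(\Gamma,p)/d^{|\Gamma|}$ then eventually stays between two positive constants, a contradiction.
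\end{proof}

\begin{Rem}
Pink also asked when marked morphisms have infinitesimal deformations. Let $\Gamma$ be large and $p>p_0(d,\epsilon)$. Over $\BZ_{(p)}$ the scheme $M_\Gamma$ is a quasi-finite local complete intersection, hence flat. Its generic fiber is reduced by the infinitesimal form of Thurston rigidity \cite{DH}. So its fiber over $p$ has length at most $\nu(\Gamma,0)$, and by Corollary \ref{Lefschetz} at most $\epsilon\,\nu(\Gamma,0)$ of its geometric points are non-reduced.
\end{Rem}

\section{Quadratic morphisms}

In this section $d=2$. The second iterate of a quadratic morphism $f$ has five fixed points, counted with multiplicity, and three of them are fixed by~$f$. Thus $f$ has at most one cycle of length~$2$. For cores this is the only obstruction.

\begin{Prop}\label{QuadCore}
A core $\Delta$ with at most one cycle of length $2$ occurs in every odd characteristic~$p$.
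\end{Prop}

\begin{proof}
Let $\Delta_0\subset\Delta$ be the union of the cycles and of the orbits of the critical elements $\gamma_1,\gamma_2$. Since $\Delta(n)$ is a mapping scheme, there are at most two cycles, and we may assume that the orbit of $\gamma_2$ runs into an end. We will mark $\Delta_0$ in such a way that the strict forward orbits of the ends avoid all marked points.

This suffices. Indeed, place the remaining ends at independent transcendental points. Then repeatedly take an unplaced $\gamma$ for which $\tau(\gamma)$ is placed. The condition on the weights shows that $s(\tau(\gamma))$ is not a critical value, so it has two preimages. A marked point among them belongs to another preimage of $\tau(\gamma)$ in~$\Delta$, and there is at most one of those. So we can place $\gamma$ at an unmarked preimage, and the avoidance property persists.

We work over a sufficiently big algebraically closed complete valued field of characteristic~$p$, and $\equiv$ means equality in the residue field. Put
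$$f(z)=\lambda(z+1/z)+\mu,\qquad x_j=f^j(1),\qquad y_j=f^j(-1),$$
and place $\gamma_1,\gamma_2$ at the critical points $1,-1$. The multiplier $1/\lambda$ at $\infty$ will always be transcendental over~$\BF_p$, so $f$ is not postcritically finite by \cite[Cor.~3.4]{Pink}. Each of the discs $H=\{|z|<1\}$ and $H'=\{|z|>1\}\cup\{\infty\}$ is mapped isomorphically onto the complement of $B=\{|z-\mu|\le|\lambda|\}$. Let $g$ and $g'$ be the inverse branches with values in $H$ and~$H'$.

\medskip
{\bf Case 1: $\gamma_1$ is fixed, or its orbit runs into an end.} Take $0<|\lambda|<1$ and $|\mu|=1$. Then $B$ is disjoint from $H\cup H'$, and $g,g'$ map $H\cup H'$ into smaller closed discs in $H,H'$. So every periodic itinerary in $\{H,H'\}$ belongs to a periodic point, which gives all the cycles we need.

If $\gamma_1$ is fixed, take $\mu=1-2\lambda$. If the two critical orbits run into different ends, take $\mu$ transcendental over $\BF_p(\lambda)$. The specializations $\mu=\pm(1-2\lambda)$ show that both critical orbits are then infinite and disjoint.

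Otherwise the orbits first meet in $\tau^a(\gamma_1)=\tau^b(\gamma_2)$, where up to symmetry either $a>b=0$ or $a,b\ge2$. As $x_j\equiv y_j\equiv\mu$ for $j\ge1$, Hensel's lemma solves the equation $x_a=-1$, respectively $x_{a-1}y_{b-1}=1$, with a unit~$\mu$. Then $x_a=y_b$, so both orbits are infinite. In the second case $x_{a-1}\ne y_{b-1}$, since otherwise both would be $\pm1$ and a critical point would be periodic. So the orbits merge exactly as prescribed.

\medskip
{\bf Case 2: $\gamma_1$ has preperiod $l$ and period $m$, and is not fixed.} The weights exclude $l=1$. Put $q:=m$ if $l=0$, and $q:=l+m-1$ if $l\ge2$. Then $q\ge2$. Let $\zeta$ be a root of unity whose order is the prime-to-$p$ part of~$q$, and take $0<|\lambda-\zeta|<1$. The sums $[j]:=1+\lambda+\dots+\lambda^{j-1}$ then satisfy $0<|[q]|<|[j]|$ for $0<j<q$. Put $\mu=\alpha/[q]$ with a unit~$\alpha$. Induction gives
$$x_j-[j]\mu\equiv2\lambda^j\quad(1\le j\le q),\qquad |x_j|>1\quad(1\le j<q).$$
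Hence $x_1,\dots,x_q$ are distinct and $x_q\equiv\alpha+2$. By Hensel's lemma we can solve $x_q=1$ with $\alpha\equiv-1$ if $l=0$, and $x_q=1/x_{l-1}$ with $\alpha\equiv-2$ if $l\ge2$. Then $1$ has preperiod $l$ and period~$m$, its orbit has at most one point in~$H$, and the orbit of $-1$ is infinite.

We may need one further cycle, of some length $t$ with $(t,m)\ne(2,2)$. For $t=1$ take~$\infty$. If $q\ge3$, the disc $D_0:=g'(H)=\{|z+\mu/\lambda|<1\}$ is disjoint from~$B$; put $u:=1$. If $q=2$, then $f^2(z)\equiv z+1/z+\alpha$ for $|z|=1$. This yields a cycle of length $2$ through a point $z\equiv-1/\alpha$. In this case let $D_0$ be the residue class of a root of $z^2+\alpha z+1$, and put $u:=2$.

In both cases $D_0$ is disjoint from $H\cup B$, and $f^u(D_0)=H$. For $t>u$ the disc $D:=g^{t-u}(D_0)$ lies in a closed disc inside~$H$, and $f^t$ maps it onto~$H$. By Rouch\'e's theorem $f^t$ has a fixed point in~$D$. Its orbit spends $t-u$ steps in $H$ and then $u$ steps outside, so its period is exactly~$t$. If $t=m\ge3$, then $u=1$, and this cycle has at least two points in~$H$. It therefore differs from the cycle in the orbit of~$1$.
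\end{proof}

\begin{Cor}\label{Quadratic}
There are absolute positive constants $N,c_1,c_2$ such that a quadratic mapping scheme $\Gamma$ with $|\Gamma|\ge N$ occurs in a given characteristic $p\ne2$ if and only if it has at most one cycle of length~$2$. In that case $c_12^{|\Gamma|}\le\nu(\Gamma,p)\le c_22^{|\Gamma|}$. Consequently there are only finitely many pairs $(\Gamma,p)$ with $p$ odd such that $\Gamma$ occurs over $\BC$ but not in characteristic~$p$.
\end{Cor}

\begin{proof}
By (\ref{Lift}) it suffices to prove existence for odd~$p$. A sequence of counterexamples with $|\Gamma|\to\infty$ would have a subsequence $\Delta(n)$ as in Lemma \ref{Subsequence}, contradicting Propositions \ref{Admissible} and \ref{QuadCore} and Theorem \ref{Main}. The estimate is Corollary \ref{LocalGlobal}~(b). Each of the finitely many smaller $\Gamma$ is lost at only finitely many primes.
\end{proof}

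\begin{Ex}\label{Loss}
Let $\Gamma_n$ consist of a cycle of length $2$ through $\gamma_1$ and another cycle of length $n$ through~$\gamma_2$. The morphisms in question have the form $f(z)=t/(z^2+2z)$ with $\gamma_2$ at~$-1$. Here $r=1$, and formula (\ref{GenericCut}) below shows that $\nu(\Gamma_n,p)/2^n$ has the same limit as $\deg_tf^n(-1)/2^n$.

Write $f^n(-1)=A_n/B_n$ with $(A_0,B_0)=(-1,1)$ and $(A_{n+1},B_{n+1})=(tB_n^2,A_n^2+2A_nB_n)$. In every characteristic $\ne2$ the greater of the two degrees is $\lfloor2^{n+1}/3\rfloor$, and the greatest common divisor is $t^{k_n}$ with $k_{n+1}\ge2k_n$. Put $w_0=-1$ and $w_{j+1}=w_j(w_j+2)/2$. In characteristic zero $f^{2j}(-1)$ has the value $w_j$ at $t=0$, and $k_n=\lfloor2^n/3\rfloor$, so the limit is~$1/3$. If $p$ divides the numerator of $w_j+2$, the same holds up to $n=2j$, but $k_{2j+1}\ge2k_{2j}+1$. It follows that
$$\lim_{n\to\infty}\nu(\Gamma_n,p)/\nu(\Gamma_n,0)\ \le\ 1-2^{-2j-1}.$$
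The numerators $3,13,217,\dots$ are odd and pairwise coprime, so this happens for infinitely many~$p$.
\end{Ex}

\bigskip\bigskip
\noindent{\bf\Large Part II: The asymptotic formula}

\bigskip
From now on $K$ is a function field of one variable over an algebraically closed field $k$ of characteristic $p$, where $p=0$ or $p>d$. No implied constant depends on $k$ or~$K$.

\section{Heights}\label{Heights}

The height $h(x)$ of $x\in\BP^n(K)$ is the degree of the pullback of $\CO(1)$ to the smooth projective curve of~$K$. For $x\in K^\times$ it is the number of zeros with multiplicity. A finite extension multiplies all heights by its degree. For $f\in K(z)$ of degree $d$ let $h(f)$ be the height of its coefficient vector.

The heights of the roots of a binary form add up to the height of the form, and the resultant gives $h(f(x))=d\,h(x)+O(h(f))$. So the canonical height $\hh(x):=\lim d^{-n}h(f^n(x))$ satisfies
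\begin{equation}\label{Canonical}
\hh(f(x))=d\,\hh(x),\qquad\hh(x)=h(x)+O(h(f)),
\end{equation}
with a constant depending only on~$d$. We also note that the Galois group of an equation $f^n(z)=b$ embeds into an iterated wreath product of copies of~$S_d$. Its order is therefore invertible in~$k$.

The next lemma is a form of \cite[Thm.~4.1]{BIJL}, and the proposition after it is proved by the method of Ingram \cite{Ingram}.

\begin{Lem}\label{Attract}
Let $g$ be conjugate to an iterate of $f$, with $g(0)=g(\infty)=0$ and $g'(0)=\lambda$. Suppose that $0<|\lambda|<1$ at some place. Then $g$ has a critical value $w\ne0,\infty$ with $|g^t(w)|=|\lambda|^t|w|$ for all $t\ge0$.
\end{Lem}

\begin{proof}
A tame covering of $\BP^1$ branched only over $0$ and $\infty$ is totally ramified there. So $g$ has a critical value $w\ne0,\infty$; take one with $|w|$ minimal. Then $g$ is \'etale over $0<|z|<|w|$. Over a complete algebraically closed field, a connected \'etale Galois covering of a punctured disc whose degree is prime to the residue characteristic is a Kummer covering (Berkovich \cite[Thm.~6.3.5]{Berkovich}, applied to an exhaustion by annuli). Since $g$ is unramified at~$0$, its local inverse at $0$ therefore extends to the disc $|z|<|w|$. This inverse is injective and omits~$\infty$. So it multiplies absolute values by $|\lambda|^{-1}$ and maps onto the disc $|z|<|w/\lambda|$. On the latter disc, which contains~$w$, we get $|g(z)|=|\lambda z|$.
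\end{proof}

\begin{Prop}\label{CritHeight}
Let $p$ be admissible and let $f\in K(z)$ be normalized, with critical points in $\BP^1(K)$. Let $h_0$ be the maximum of $\hh$ on the critical points. Then $h(f)=O(h_0)$, with a constant depending only on~$d$.
\end{Prop}

\begin{proof}
Let $\sigma$ be the quasi-finite morphism from Proposition \ref{Admissible}, over $\BZ$ with the finitely many inadmissible primes inverted. By noetherian induction, $\CN$ has a finite stratification such that on each stratum every affine coordinate satisfies a polynomial equation with coefficients in $\BZ[\sigma]$ and nowhere vanishing leading coefficient. Hence $h(f)=O(h(\sigma(f)))$. After a finite extension of $K$ we thus have $h(f)=O(h(\lambda))$ for the multiplier $\lambda$ of a fixed point of some $f^u$ with $u=O(1)$.

We may assume that $\lambda\ne0$. Move the fixed point to $0$ and another of its preimages to~$\infty$. This turns $f^u$ into a morphism $g$ as in Lemma \ref{Attract}, by a conjugation of height $O(h(f))$. Fix $t\ge1$ and let $w$ run through the critical values of $g$ with $w,g^t(w)\ne0,\infty$. Applying the lemma at all zeros of~$\lambda$, and then (\ref{Canonical}), we obtain
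$$t\,h(\lambda)\ \le\ \sum_wh\bigl(g^t(w)/w\bigr)\ =\ O\bigl(d^{u(t+1)}h_0+h(f)\bigr),$$
with a constant independent of~$t$. For a sufficiently large $t$, depending only on~$d$, the term $h(f)$ is absorbed by the left hand side.
\end{proof}

Now let $p$ be admissible and let $\Delta$ be large with ends $a_1,\dots,a_r$. We identify the elements of $\Delta$ with the corresponding marked points over $M_{\Delta,k}\subset\BA^m$. For an irreducible curve $C\subset M_{\Delta,k}$ let $\deg C$ be the degree of its closure in~$\BP^m$, and let $\hh_C$ be the canonical height over~$k(C)$. The heights of $f$ and of the marked points are at most $\deg C$. Conversely, every $y\in\Delta$ is preperiodic or maps to an end, so
\begin{equation}\label{Flow}
\hh_C(y)\le\max\nolimits_l\hh_C(a_l),
\end{equation}
where an empty maximum is zero. By Proposition \ref{CritHeight} and (\ref{Canonical}), the height of each coordinate on $\BA^m$ is at most a constant multiple of this maximum. So for some $\kappa$ depending only on $\Delta$ we have
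\begin{equation}\label{Big}
\deg C\le\kappa\cdot\max\nolimits_l\hh_C(a_l).
\end{equation}

\begin{Lem}\label{Dimension}
Let $I\subset\{1,\dots,r\}$, and for $l\in I$ let $t_l\ge1$ and $y_l\in\Delta$. Then the locus in $M_{\Delta,k}$ where $f^{t_l}(a_l)=y_l$ for all $l\in I$ has dimension at most $r-|I|$.
\end{Lem}

\begin{proof}
Otherwise, for every $J$ it contains a curve $C$ on which $f^J(a_l)$ is constant for all $l\notin I$. For these $l$ we have $\hh_C(a_l)=O(d^{-J}\deg C)$. For $l\in I$ we have $\hh_C(a_l)\le d^{-1}\max_i\hh_C(a_i)$ by (\ref{Flow}). So the maximum is $O(d^{-J}\deg C)$, which contradicts (\ref{Big}) for large~$J$.
\end{proof}

\section{Jets of iterated preimages}\label{Jets}

In this section and the next, $f\in K(z)$ is normalized of degree~$d$, and $p$ need not be admissible. Let $\partial$ be a non-zero $k$-derivation of~$K$. Its kernel $K_0$ is $k$ if $p=0$, and $K^p$ otherwise. It extends to the separable closure of~$K$, over which the critical points and all iterated preimages of points of $\BP^1(K)$ are defined.

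Let $T$ be the total space of the tangent bundle of $\BP^1$ over~$\bar K$, with affine coordinates $(X,Y)$. The \emph{jet} of a separable point $x$ is $(x,\partial x)\in T$, and the jet of $\infty$ is the zero vector. Differentiating the coefficients of $f$ gives a regular section $\eta$ of~$f^*T$, which vanishes if and only if $f$ is defined over~$K_0$. By the chain rule, the morphism
$$F\colon T\to T,\qquad(X,Y)\mapsto\bigl(f(X),\,f'(X)Y+\eta(X)\bigr)$$
sends the jet of $x$ to the jet of~$f(x)$. A \emph{horizontal curve} is an irreducible closed curve in $T$ which dominates~$\BP^1$. Its degree is that of its equation in $X,Y$.

We start with a quantitative version of the familiar orbifold argument for invariant differentials (compare \cite{DH}).

\begin{Lem}\label{Differentials}
For every $B$ there exists $t_0=t_0(d,B)$ such that for $t\ge t_0$ and every non-zero rational differential $\omega=\varphi(X)\,\dd X^{w}$ of weight $w\ge1$, the pullback $(f^t)^*\omega$ has more than $B$ zeros and poles, counted with multiplicity.
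\end{Lem}

\begin{proof}
Suppose that it has at most~$B$. Put $\theta(y)=1+\ord_y(\omega)/w$, and define $\theta^*$ likewise for the pullback. If $e(x)$ denotes the ramification index of $f^t$ at~$x$, tameness gives $\theta^*(x)=e(x)\,\theta(f^t(x))$.

Let $y=f^u(c)\in P(f)$. The preimages of $c$ under $f^{t-u}$ show that $\sum_{f^t(x)=y}(e(x)-1)\ge d^{t-5}$. If $\theta(y)=1$, this sum equals $\sum(\theta^*(x)-1)\le B$. So $\theta(y)\ne1$ for large~$t$. Then all but at most $B$ preimages of $y$ are ramified, and $y$ has at most $B+d^t/2$ preimages. As $|P(f)|\ge5$, the Riemann-Hurwitz formula yields $5(d^t/2-B)\le2d^t-2$, which bounds~$t$.
\end{proof}

Over the generic point of $\BP^1$ the morphism $F$ is a base change of the separable extension $\bar K(X)/\bar K(f(X))$. So a horizontal curve $Z$ maps with degree $\le d$ to the closure $Z'$ of $F(Z)$. Equality holds if and only if $Z$ is, over the generic point, the whole scheme theoretic preimage of~$Z'$.

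\begin{Lem}\label{Chain}
For every $\delta$ there exists $t=t(d,\delta)$ with the following property. Let $Z_0$ be a horizontal curve of degree $\le\delta$, and let $Z_s$ be the closure of $F^s(Z_0)$. If $Z_s\to Z_{s+1}$ has degree $d$ for all $s<t$, then $\eta=0$ and $Z_t$ is the zero section.
\end{Lem}

\begin{proof}
Let $P_s\in\bar K(X)[Y]$ be the monic irreducible equation of~$Z_s$. By hypothesis $P_s$ is a multiple of $P_{s+1}(f,f'Y+\eta)$ by a power of~$f'$. So $P_s=Q_s(Y^q)$ with $Q_s$ separable of degree~$m$, where $m$ and $q$ are independent of~$s$, and $q$ is $1$ or a power of~$p$.

We look for functions $D_s\in\bar K(X)$ and an integer $w\ge1$ with
\begin{equation}\label{Pullback}
D_{s+1}\circ f=(f')^wD_s,
\end{equation}
that is, $f^*(\dd X^w/D_{s+1})=\dd X^w/D_s$. By Lemma \ref{Differentials}, such a chain of non-zero functions has bounded length if $w$ and the degree of its first member are bounded.

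If $m\ge2$, the discriminants of the $Q_s$ satisfy (\ref{Pullback}) with $w=qm(m-1)$. This is impossible for large~$t$. So $P_s=Y^q-u_s(X)$, where
$$u_{s+1}\circ f=(f')^qu_s+\eta^q.$$
If $q>1$, irreducibility shows that $u_s$ is not a $p$-th power, so $u_s'\ne0$. Differentiating with respect to $X$ gives (\ref{Pullback}) with $D_s=u_s'$ and $w=q-1$. This is again impossible.

So $q=1$, and $Z_s$ is the graph of the rational vector field~$u_s$. Since $\eta$ is regular, the polar divisor of the vector field $u_s$ is at least the pullback of that of~$u_{s+1}$. As $u_0$ has at most $\delta$ poles, $u_s$ is regular once $d^s>\delta$. From there on the differences $D_s=u_{s+1}-u_s$ have degree $\le2$ and satisfy (\ref{Pullback}) with $w=1$. For large $t$ they must vanish. Thus $u_t$ is a regular vector field whose graph is invariant under~$F$.

The fiber of $T$ over a critical point $c$ is contracted by $F$ to one point, which must be the jet of~$f(c)$. So the graph of $u_t$ contains the jets of all postcritical points. Hence $u_t$ vanishes at $0,1,\infty$ and is zero. Invariance then gives $\eta=0$.
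\end{proof}

\begin{Prop}\label{Density}
For all $\delta\ge1$ and $0<\epsilon<1$ there exists $j_0=j_0(d,\delta,\epsilon)$ with the following property. Let $j\ge j_0$, let $b\in K$ not be a critical value of~$f^j$, and suppose that $f$ and $b$ are not both defined over~$K_0$. Then a non-zero polynomial in $\bar K[X,Y]$ of degree $\le\delta$ vanishes at the jets of at most $\epsilon d^j$ finite points of $f^{-j}(b)$.
\end{Prop}

\begin{proof}
For $s\le j$ let $\Sigma_s$ be the set of the $d^s$ jets of $f^{-s}(b)$. After replacing $\epsilon$ by $\epsilon/\delta$ we may assume that the polynomial is irreducible. A vertical line contains at most one jet. So suppose that a horizontal curve $Z_0$ of degree $\le\delta$ contains more than $\epsilon d^j$ points of~$\Sigma_j$. Let $Z_s$ be the closure of $F^s(Z_0)$, and let $e_s\le d$ be the degree of $Z_s\to Z_{s+1}$.

The degree of~$Z_s$, and hence its number of singular points, is bounded in terms of $d,\delta,s$. A smooth point of $Z_s$ has at most $e_0\cdots e_{s-1}$ preimages in~$Z_0$, and any point has at most $d^s$ preimages in~$\Sigma_j$. Therefore
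$$\epsilon d^j\ <\ e_0\cdots e_{s-1}\,d^{j-s}+O_{d,\delta,s}(1).$$
If $j$ is large in terms of~$s$, we get $\prod_{i<s}(e_i/d)\ge\epsilon/2$. The number of $i<s$ with $e_i<d$ is then at most an integer $A=A(d,\epsilon)$.

Choose $0=s_0<s_1<\dots<s_{A+1}$ recursively, such that $s_{i+1}-s_i$ is the number from Lemma \ref{Chain} for the degree bound of~$Z_{s_i}$, and apply the above with $s=s_{A+1}$. On one of the $A+1$ intervals all degrees equal~$d$. So $\eta=0$, and some $Z_{s_i}$ is the zero section. This section is then invariant and meets $\Sigma_{j-s_i}$, so it contains the jet of~$b$. Thus also $\partial b=0$, contrary to the assumption.
\end{proof}

\section{Simple zeros}

\begin{Thm}\label{ABC}
For every $\epsilon>0$ there exist $j$ and $c$, depending only on $d$ and~$\epsilon$, with the following property. Let $K$ have genus~$g$, let $f\in K(z)$ be normalized of degree~$d$, and let $b\in K$ not be a critical value of~$f^j$. Suppose that $f$ and $b$ are not both defined over~$K_0$. Then for every $x\in\BP^1(K)$ the function $f^j(x)-b$ has at least
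$$(1-\epsilon)\,d^j\,h(x)-c\,\bigl(h(f)+h(b)+g\bigr)$$
simple zeros.
\end{Thm}

\begin{proof}
We may assume that $\epsilon<1$. Choose $\delta\ge4/\epsilon$, and then $j\ge j_0(d,\delta,\epsilon)$ with $N:=d^j\ge1/\epsilon$. Put $H:=h(f)+h(b)+g$. Implied constants may depend on $d$ and~$\epsilon$. If $x=\infty$ or $f^j(x)\in\{b,\infty\}$, then $h(x)=O(H)$ and the statement is vacuous, so we exclude these cases.

Let $R$ be the number of distinct zeros of $f^j(x)-b$. With multiplicity there are at most $Nh(x)+O(H)$ zeros, so at least $2R-Nh(x)-O(H)$ are simple. After rescaling $\epsilon$ it therefore suffices to show that
\begin{equation}\label{Radical}
R\ \ge\ (1-3\epsilon)\,N\,h(x)-O(H).
\end{equation}
The splitting field of $f^j(z)=b$ is a tame extension of bounded degree, and the discriminant shows that it is ramified at $O(H)$ places. So it has genus $O(H)$. The hypotheses persist over it, and (\ref{Radical}) descends from it to~$K$. We may thus assume that all $\beta\in f^{-j}(b)$ are rational over~$K$. By Riemann-Roch we can choose $\partial$ with at most $3g$ poles. Then all $\beta$ and $\partial\beta$ have height $O(H)$.

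\medskip
The polynomials in $X,Y$ of degree $\le\delta$ form a space of dimension $w=\binom{\delta+2}2$. We collect the finite $\beta$ into disjoint groups of size $w-1$, as follows. As long as more than $\epsilon N$ of them remain, evaluation at their jets is injective on this space, by Proposition \ref{Density}. So we can pick $w$ of these jets on which evaluation is bijective. The corresponding Lagrange basis spans the constants, so one of its members $P$ satisfies
$$P(x,\partial x)\ne0.$$
The $w-1$ points at whose jets $P$ vanishes by construction form the next group~$G$. By Cramer's rule the coefficients of $P$ have height $O(H)$. In the end at least $(1-2\epsilon)N$ points are grouped, in at most $2N/\delta^2$ groups.

We claim that each group satisfies
\begin{equation}\label{Excess}
\sum_{\beta\in G}\ \sum_v\max\{0,\,v(x-\beta)-1\}\ \le\ 2\delta\,h(x)+O(H),
\end{equation}
where $v$ runs through the places of~$K$. Take an effective divisor $E$ of degree $O(H)$ which bounds the poles of~$\partial$, of the coefficients of~$P$, and of all $\beta$ and $\partial\beta$, as well as the zeros of all differences $\beta-\beta'$. Given~$v$, choose $\beta\in G$ such that $\mu:=v(x-\beta)$ is maximal, and suppose that $\mu\ge1$. Every other $\beta'\in G$ has $v(x-\beta')\le v(\beta-\beta')\le E_v$. Moreover $v(\partial x-\partial\beta)\ge\mu-1-E_v$. The Taylor expansion of $P$ at its zero $(\beta,\partial\beta)$ now gives
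$$v\bigl(P(x,\partial x)\bigr)\ \ge\ \mu-1-(\delta+1)E_v.$$
So the left hand side of (\ref{Excess}) is at most $h(P(x,\partial x))+O(H)$. The polar divisors of $x$ and $\partial x$ are both bounded by $E$ plus twice that of~$x$. Hence $h(P(x,\partial x))\le2\delta h(x)+O(H)$, proving the claim.

Each $x-\beta$ has $h(x)+O(H)$ zeros with multiplicity. By (\ref{Excess}), the numbers of distinct zeros of $x-\beta$ for all grouped $\beta$ add up to at least $(1-2\epsilon-4/\delta)Nh(x)-O(H)$. Outside $O(H)$ places, $f$ has good reduction, $b$ and the $\beta$ are integral, and the $\beta$ remain distinct. There a zero of $x-\beta$ is a zero of $f^j(x)-b$ and determines~$\beta$. This proves (\ref{Radical}).
\end{proof}

To apply this theorem we need a genus bound that tolerates excess components.

\begin{Lem}\label{Genus}
Let $X$ be smooth and projective of dimension $n+1$ over~$k$. Let $Z$ be the common zero scheme of sections of line bundles $L_1,\dots,L_n$. Let $C\subset Z$ be an irreducible curve of geometric genus~$g$, at whose generic point $Z$ is smooth of dimension~$1$. Then $2g-2\le\deg L|_C$ for $L:=\omega_X\otimes L_1\otimes\dots\otimes L_n$.
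\end{Lem}

\begin{proof}
The Koszul complex of the sections maps to $\CO_C$, and it is a resolution near the generic point of~$C$. Dualizing gives a homomorphism $\omega_C=\mathcal Ext^n(\CO_C,\omega_X)\to L|_Z\to L|_C$, which is an isomorphism at that point. Let $\pi\colon\tilde C\to C$ be the normalization. Composing with the trace map gives a generically bijective $\CO_C$-linear map $\pi_*\omega_{\tilde C}\to\pi_*\pi^*L$. It is multiplication by a rational section, so it defines a non-zero homomorphism $\omega_{\tilde C}\to\pi^*L$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

Fix a core $\Delta$ and an admissible~$p$. Take $k$ of infinite transcendence degree over the algebraic closure $k_0$ of its prime field. Implied constants depend only on~$\Delta$, and those in $O_\epsilon$ also on~$\epsilon$. Let $W$ be an irreducible component of $M_{\Delta,k}$, if there is one, with its reduced structure. It is defined over~$k_0$, and it has dimension $r$ by Proposition \ref{Moduli} and Lemma \ref{Dimension}. By B\'ezout's inequality the number and the degrees of the components are $O(1)$.

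Fix $J\ge1$. After renumbering we may assume that $J\le n_1\le\dots\le n_r$. Let $\ell_1,\dots,\ell_r$ be affine linear forms on $\BA^m$ whose coefficients are algebraically independent over~$k_0$. We compare the divisors
$$E_i\colon\ f^{n_i}(a_i)=b_i\qquad\text{and}\qquad G_i\colon\ f^J(a_i)=\ell_i.$$
More precisely, write $f^t(a_i)=(A_t:B_t)$ with polynomials of degree $O(d^t)$ which have no common zero on~$M_\Delta$. The equations are $A_{n_i}=b_iB_{n_i}$ and $A_J=\ell_iB_J$.

The $G_l$ satisfy Bertini's theorem in the following form.
\begin{quote}
$(*)$ Let $X\subset W$ be an irreducible subvariety over~$k_0$. Every component of its intersection with $s$ of the $G_l$ has codimension $s$ in $X$ and meets every dense open subset defined over~$k_0$. At its generic point the differentials of the $s$ equations on $X$ are linearly independent. If $s<\dim X$, they remain so together with any given non-zero rational $1$-form on $X$ over~$k_0$.
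\end{quote}
Indeed, as the $\ell_l$ vary, the incidence variety is an affine bundle over an open subset of~$X$, hence empty or irreducible. And at a given point of $X$ the differentials of the $\ell_l$ can be prescribed freely.

By $(*)$ and Lemma \ref{Dimension}, all intersections below are proper. They are therefore defined as effective cycles on~$W$, independently of the order of the factors \cite[Thm.~2.4]{Fulton}. If $C\subset W$ is a closed irreducible curve defined independently of~$\ell_i$, then
\begin{equation}\label{GenericCut}
\deg(C\cdot G_i)=d^J\hh_C(a_i)+O(\deg C).
\end{equation}
This follows from (\ref{Canonical}), because the generic constant term of $\ell_i$ keeps the zeros of $f^J(a_i)-\ell_i$ away from the boundary of~$C$.

\medskip
We now exchange the $G_i$ for the $E_i$ one at a time. Put
\begin{align*}
Z_i&:=W\cdot E_1\cdots E_i\cdot G_{i+1}\cdots G_r, & w_i&:=d^{\,n_1+\dots+n_i+(r-i)J} &&(0\le i\le r),\\
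Y_i&:=W\cdot E_1\cdots E_{i-1}\cdot G_{i+1}\cdots G_r, & y_i&:=w_i/d^{n_i}=w_{i-1}/d^J &&(1\le i\le r).
\end{align*}
Then $Y_i$ is a $1$-cycle of degree $O(y_i)$, with $Y_i\cdot G_i=Z_{i-1}$ and $Y_i\cdot E_i=Z_i$. Each of its components satisfies $\deg(C\cdot E_i)\le d^{n_i}\hh_C(a_i)+O(\deg C)$. Comparing with (\ref{GenericCut}) gives $\deg Z_i/w_i\le\deg Z_{i-1}/w_{i-1}+O(d^{-J})$, and hence
\begin{equation}\label{Upper}
\deg Z_r/w_r\ \le\ \deg Z_0/w_0+O(d^{-J}).
\end{equation}

For the opposite inequality fix $0<\epsilon<1$, take $j$ as in Theorem \ref{ABC}, and assume that $n_1\ge j$. General linear projections to hypersurfaces provide $m-r$ polynomials of degree $\le\deg W$ which vanish on $W$ and have independent differentials at its generic point. Let $W^\circ\subset W$ be a dense open subset over $k_0$ on which these differentials are independent, which meets no other component, and on which
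$$f^t(a_l)\ne b_i\qquad\text{for all $i,l$ and $1\le t\le j$.}$$
By Lemma \ref{Dimension} such a subset exists, and we can take it to be the complement in the closure of $W$ in $\BA^m$ of a hypersurface of degree $O_\epsilon(1)$. As $b_i$ is not in the image of~$\tau$, the orbit of a marked point can arrive at $b_i$ only after passing through an end. So on $W^\circ$ no $b_i$ is a critical value of~$f^j$.

Let $T_i$ be the number of points of $Z_i$ in $W^\circ$ at which its $r$ equations have independent differentials on~$W$. By $(*)$ we have $T_0=\deg Z_0$. Call a component $C$ of $Y_i$ \emph{regular} if it has a point in $W^\circ$ at which the $r-1$ equations of $Y_i$ have independent differentials. Call a place of $k(C)$ \emph{bad} if it is not centered at such a point.

\begin{Lem}\label{Small}
The genus and the number of bad places of a regular component $C$ of $Y_i$ are $O_\epsilon(n_i\deg C)$.
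\end{Lem}

\begin{proof}
Introduce the points $x_{l,s}=f^s(a_l)$ as new variables in~$\BP^1$, for $1\le s\le n_l$ if $l<i$, and for $1\le s\le J$ if $l>i$. Their number is $S\le rn_i$. On $C$ each of them is mapped by an iterate of $f$ to $b_l$ or~$\ell_l$. By (\ref{Canonical}) each therefore has height $O(\deg C)$.

In $\BP^m\times(\BP^1)^S$ consider the $m-r$ equations of~$W$, the $S$ equations $x_{l,s}=f(x_{l,s-1})$ with $x_{l,0}=a_l$, and the $r-1$ equations $x_{l,n_l}=b_l$ or $x_{l,J}=\ell_l$. They cut out a birational copy of $C$ transversally at its generic point. Each has bounded degrees and involves at most two of the new variables, so its line bundle has degree $O(\deg C)$ on that copy. The canonical bundle of the ambient space has negative degree on it. By Lemma \ref{Genus} the genus is $O(n_i\deg C)$.

Choose affine coordinates on the factors $\BP^1$ in which no $x_{l,s}$ is identically infinite on~$C$. In each row of the Jacobian matrix of these equations, the poles of the entries are bounded by one divisor of degree $O(\deg C)$. So a non-zero maximal minor has $O(n_i\deg C)$ zeros. A bad place is such a zero, or a pole of a coordinate, or one of the $O_\epsilon(\deg C)$ places outside~$W^\circ$.
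\end{proof}

\begin{Lem}\label{Moves}
On a regular component $C$ of~$Y_i$, the morphism $f$ and the point $b_i$ are not both defined over the field of functions with differential zero.
\end{Lem}

\begin{proof}
Let $X$ be a component of $W\cap E_1\cap\dots\cap E_{i-1}$ containing~$C$. By the last part of $(*)$ it suffices to prove the assertion for $X$ in place of~$C$. Suppose that the ratios of the coefficients of $f$ have differential zero on~$X$. Then so do the critical points, each being a simple root of a suitable derivative of the Wronskian. Since $\Delta(n)$ is a mapping scheme, every marked point on $X$ lies in the forward orbit of a critical point or of one of $b_i,\dots,b_r$. So $\dd b_i,\dots,\dd b_r$ span the differentials of all coordinates on~$X$. As $\dim X=r-i+1$, they form a basis, and $\dd b_i\ne0$.
\end{proof}

We can thus apply Theorem \ref{ABC} on each regular component $C$ of~$Y_i$, with $x=f^{n_i-j}(a_i)$ and $b=b_i$. A simple zero at a place that is not bad gives a point counted by~$T_i$, and this point determines $C$ and the place. On the other hand, every point counted by $T_{i-1}$ lies on a regular component. Let $A$ be the sum of $\hh_C(a_i)$ over the regular components. Lemma \ref{Small} and (\ref{GenericCut}) give
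$$T_i\ \ge\ (1-\epsilon)\,d^{n_i}A-O_\epsilon(n_iy_i),\qquad T_{i-1}\ \le\ d^JA+O(y_i).$$
Divide by $w_i$ and $w_{i-1}$ respectively, and combine these inequalities for all~$i$. Since $\deg Z_0=O(w_0)$, we obtain
\begin{equation}\label{Lower}
T_r/w_r\ \ge\ \deg Z_0/w_0-O(\epsilon+d^{-J})-O_\epsilon(n_1d^{-n_1}).
\end{equation}

\medskip
Let $Z$ be the set of all points of $M_\Delta(k)$ lying on $E_1,\dots,E_r$. At each of them the marking extends uniquely to an equivariant map on $\Delta(n)$. The number $\nu(\Delta(n),p)$ counts the points where this extension is injective.

\begin{Lem}\label{Collisions}
The extension fails to be injective at only $O(d^{|n|-n_1/2})$ points of~$Z$.
\end{Lem}

\begin{proof}
Suppose that two distinct inserted elements have the same image. Apply $\tau$ until one of them reaches~$\Delta$. They cannot both do so at the same step, because the $b_i$ have distinct images. So in any case an inserted element collides with an element of~$\Delta$, which means that $f^t(a_l)=y$ for some $y\in\Delta$ and $0<t<n_l$.

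We may assume that $t\le n_l-n_1/2$. Indeed, otherwise $y$ arrives at $b_l$ in fewer than $n_1/2$ steps. It must pass through an end, so $f^{t'}(a_{l'})=b_l$ with $0<t'<n_1/2\le n_{l'}-n_1/2$, and we use this relation instead.

By Lemma \ref{Dimension}, the relation $f^t(a_l)=y$ and the $E_i$ for $i\ne l$ have finitely many common solutions. By B\'ezout's inequality their number is $O(d^{|n|-n_l+t})$. Now sum over $l,y,t$.
\end{proof}

Put $v_J(p):=d^{-rJ}\sum_W\deg Z_0$, which is $O(1)$ and independent of~$n$. We have $\sum_WT_r\le|Z|\le\sum_W\deg Z_r$ and $w_r=d^{|n|}$. Take $\epsilon=d^{-J}$. Then (\ref{Upper}), (\ref{Lower}) and Lemma \ref{Collisions} show that
$$\nu(\Delta(n),p)/d^{|n|}=v_J(p)+O(d^{-J})$$
as soon as $\min n_i$ exceeds a bound depending only on $\Delta$ and~$J$. Hence $v_J(p)$ converges as $J\to\infty$, uniformly in~$p$. We define $\vol(\Delta,p)$ as its limit. This proves (a) and the upper bound in~(b). If $\Delta$ does not occur, the sum is empty and $\vol(\Delta,p)=0$.

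\medskip
For (c), let $\ell_1,\dots,\ell_r$ vary in an affine space over $\BZ[1/d!]$. The equations $G_1,\dots,G_r$ on $M_\Delta$ define a scheme of finite type over that space. By $(*)$, the number of geometric points of its fiber over the generic point of characteristic $p$ is $d^{rJ}v_J(p)$. The number of geometric points in the fibers is constant on a dense open subset of the base. So for fixed $J$ we have $v_J(p)=v_J(0)$ for almost all~$p$, and (c) follows from the uniform convergence.

\medskip
It remains to prove the lower bound in (b). For $I\subset\{1,\dots,r\}$ let $D(I)$ be the degree of the cycle $W\cdot\prod_{l\in I}G_l$. Thus $D(\varnothing)\ge1$. If $|I|<r$, cut this cycle with generic hyperplanes down to a $1$-cycle $\sum m_CC$, again of degree~$D(I)$. For $l\in I$ we have $f^J(a_l)=\ell_l$ on~$C$, so $\hh_C(a_l)=O(d^{-J}\deg C)$. For large $J$ the maximum in (\ref{Big}) is therefore attained outside~$I$. So some $l\notin I$ satisfies $\sum m_C\hh_C(a_l)\ge D(I)/(r\kappa)$. By (\ref{GenericCut}), and again for large~$J$, we get
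$$D(I\cup\{l\})\ \ge\ \frac{d^J}{2r\kappa}\,D(I).$$
After $r$ such steps we have $\deg Z_0\ge(2r\kappa)^{-r}d^{rJ}$. Thus $\vol(\Delta,p)\ge(2r\kappa)^{-r}$ whenever $\Delta$ occurs in characteristic~$p$, and Theorem \ref{Main} is proved. \qed

\end{document}
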